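# Steady planar Navier–Stokes flows that vanish at infinity: arbitrary data with one mirror symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the stationary Navier–Stokes equations with zero velocity at infinity, in a planar exterior domain or in the whole plane, for data of arbitrary size that are symmetric about one line. The total flux is arbitrary and the net force need not vanish. In particular, outside a disc there is a flow that equals any given constant on the boundary and tends to zero at infinity. The existence of such flows was open even for small data. We also construct the flow driven by a point force, the planar analogue of Landau's jet.

## 1. Introduction

Let $\Omega=\mathbb R^2\setminus(\mathcal O_1\cup\dots\cup\mathcal O_N)$, where the obstacles $\mathcal O_j$ are disjoint compact sets bounded by smooth Jordan curves. We allow $N=0$, that is, $\Omega=\mathbb R^2$. Write $z=(x,y)$ and $r=|z|$, and consider
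$$
-\Delta u+u\cdot\nabla u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=a\ \text{ on }\partial\Omega,\qquad u\to0\ \text{ as }r\to\infty. \tag{1.1}
$$

### Known results

Leray's method [17] produces solutions with $\nabla u\in L^2$, called D-solutions. Korobkov, Pileckas and Russo constructed them for zero total flux [15], and for arbitrary fluxes under one mirror symmetry [13]. Guillod, Korobkov and Ren constructed them in the whole plane [8]. Every D-solution has a uniform limit at infinity [14]. The difficulty is that, in two dimensions, the construction does not identify this limit. See [5, 16] for surveys.

The limit zero has been obtained in the following situations.

* **Symmetry that forces the mean of $u$ over circles to vanish.** For two perpendicular mirror symmetries, see Galdi [5] and Yamazaki [20]. Pileckas and Russo [19] treat large data.
* **The whole plane with $\int f=0$.** This is due to Guillod, Korobkov and Ren [8]; see also [7].
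* **Small perturbations of explicit rotating or sink flows outside a disc.** Hillairet and Wittwer [12] treat fast rotation, and Higaki [11] treats suction with flux larger than $4\pi$. Extensions appear in [10, 18].

In the first two situations the net force on the fluid is zero. The same holds for any solution that is $O(1/r)$, such as those of [11, 12].

When the net force is not zero, the linear problem has no decaying solution. This is the Stokes paradox. For the nonlinear problem, Guillod and Wittwer [9] predicted jet-like solutions by formal asymptotics and numerics, but to my knowledge no existence theorem was available. Two basic cases are recorded as open:

* a solution that is a nonzero constant on $\partial\Omega$ and zero at infinity, even for small data [15, Introduction];
* the whole-plane problem with $\int f\neq0$, which is part of the "key open problem" of [8, §1.3].

### New results

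We call $\Omega$ *symmetric* if it is invariant under $y\mapsto-y$. We call a vector field *symmetric* if its first component is even in $y$ and its second is odd. This class contains the constant fields $\mu e_1$ and allows a net force along the $x$-axis, so the Stokes paradox persists in it.

**Theorem 1.** *Let $\Omega$, $a\in H^{1/2}(\partial\Omega)$ and $f\in L^2(\Omega)$ be symmetric, and let $f$ have bounded support. If an obstacle does not meet the $x$-axis, assume that $a$ has zero flux through its boundary. Then (1.1) has a symmetric weak solution $u\in H^1_{\rm loc}(\overline\Omega)$ with $\nabla u\in L^2(\Omega)$, and $u\to0$ uniformly at infinity.*

There is no smallness assumption, and no condition on the net force or on the fluxes through obstacles that meet the axis. In particular, (1.1) is solvable:

* outside a disc, with $f=0$ and $a$ any constant vector;
* in any symmetric exterior domain, with $f=0$ and $a=\lambda e_1$ for any $\lambda\in\mathbb R$;
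* in the whole plane, for every symmetric compactly supported $f\in L^2$, whatever the value of $\int f$.

**Theorem 2 (the planar jet).** *For every $F>0$ there is a symmetric $u\in L^4_{\rm loc}(\mathbb R^2)\cap C^\infty(\mathbb R^2\setminus\{0\})$ such that*
$$
-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=F\delta_0e_1,\qquad \operatorname{div}u=0
$$
*in distributions, $\nabla u\in L^2(\{r>1\})$, and $u\to0$ uniformly at infinity. Its vorticity is positive for $y>0$, and $u_1(x,0)>0$ for $x\ne0$.*

We do not prove uniqueness or a decay rate, and (1.1) without symmetry remains open. Section 8 shows that when the net force is nonzero our solutions are not $o(r^{-1/2})$.

### Method

We exhaust $\Omega$ by increasingly *elongated* rectangles and impose *zero vorticity* on their boundaries. Suppose the limit solution tends to $\mu e_1$ with $\mu\neq0$.

1. A barrier argument gives sharp decay of the vorticity, uniformly in the approximation, up to the first radius $R_n$ at which the flow stops being almost uniform (Section 5).
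2. The boundary condition prevents energy from entering from infinity. This forces the vorticity in the upper half-plane to have one sign, to leading order (Sections 4 and 6).
3. Rescaling by $R_n$ gives an Euler flow with constant vorticity on each nodal domain of its stream function. The sign information leaves one nodal domain in the upper half. By the elongation it has infinite area, so its vorticity is zero. This contradicts the choice of $R_n$ (Section 7).

Several ingredients come from earlier work. The function $\gamma$ below and the use of $\sqrt\psi$ are due to Amick [1]. Lemma 6 follows Gilbarg and Weinberger [6]. Rescaling to an Euler flow is used in [1, 8], and constant vorticity in eddies is the Prandtl–Batchelor principle [2]. Our flux carrier is a variant of Fujita's virtual drain [3].

## 2. Preliminaries

We write $B_r$ for the disc of radius $r$ about the origin and $\bar g(r)$ for the mean of $g$ over $\partial B_r$. Put
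$$v^\perp=(-v_2,v_1),\qquad \nabla^\perp=(-\partial_y,\partial_x),\qquad \operatorname{curl}\psi=(\psi_y,-\psi_x).$$
Besides standard elliptic theory and Hopf's extension, we use two published results on the unforced equations.

**(A)** ([6, 14].) If $(u,p)$ is a solution outside a disc and $\nabla u\in L^2$, then $u$ and $p$ converge uniformly to constants at infinity, and the vorticity tends to zero.

**(B)** ([8, first basic estimate].) There is an absolute constant $C_*$ such that every D-solution in $\{r_1\le r\le r_2\}$ satisfies
$$
|\bar u(r_1)-\bar u(r_2)|\le C_*\Big(1+\frac1{r_1m}\Big)\|\nabla u\|_{L^2(r_1<r<r_2)},\qquad m=\max_{i=1,2}|\bar u(r_i)|.
$$
We need (B) only when $\Omega=\mathbb R^2$.

For a smooth unforced solution, write $u=\operatorname{curl}\psi$ locally and set
$$
\omega=\operatorname{rot}u=\partial_xu_2-\partial_yu_1=-\Delta\psi,\qquad L=\Delta-u\cdot\nabla,
$$
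$$
\Phi=p+\tfrac12|u|^2,\qquad \gamma=\Phi+\psi\omega,\qquad J=\Phi u+\omega u^\perp .
$$
Since $u^\perp=\nabla\psi$, the equations give
$$
L\omega=0,\qquad \nabla\Phi=\nabla^\perp\omega-\omega\nabla\psi,\qquad \nabla\gamma=\nabla^\perp\omega+\psi\nabla\omega,\qquad \operatorname{div}J=-\omega^2. \tag{2.1}
$$
It follows that
$$\Delta\gamma=(\nabla\psi+\psi u)\cdot\nabla\omega,\qquad (1+\psi^2)\nabla\omega=\psi\nabla\gamma-\nabla^\perp\gamma .$$
Thus $\gamma$ solves a linear elliptic equation with no zeroth-order term. It obeys the strong maximum principle and Hopf's lemma.

For a symmetric solution, $p$ is even in $y$ and $\omega$ is odd. Multiplying $L\omega=0$ by $g^2\omega$, where $g$ is a Lipschitz cutoff that need not vanish on the axis, gives
$$
\int_{y>0}g^2|\nabla\omega|^2\le\int_{y>0}\omega^2\big(4|\nabla g|^2+u\cdot\nabla (g^2)\big). \tag{2.2}
$$

## 3. The approximation

The core of the paper is the following statement, proved in Sections 4–7.

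**Theorem 3.** *Let $h_n\to\infty$ and $\ell_n/h_n\to\infty$. Let $D_n$ be a smooth convex symmetric domain obtained from $(-\ell_n,\ell_n)\times(-h_n,h_n)$ by rounding it within a fixed distance of the corners. Put $\Gamma_n=\partial D_n$ and $G_n=\overline{D_n}\setminus B_{r_0}$.*

*Let $(u_n,p_n)$ be smooth symmetric unforced solutions on $G_n$, all with the same flux $\phi$ out of $B_{r_0}$. With $\nu$ the outer normal, assume*
$$
\omega_n=0\ \text{ on }\Gamma_n,\qquad \sup_n\Big(\int_{\Gamma_n}|u_n\cdot\nu|+\int_{G_n}|\nabla u_n|^2\Big)<\infty .
$$
*If $(u_n,p_n)\to(u,p)$ in $C^\infty_{\rm loc}(\{r\ge r_0\})$, then $u\to0$ uniformly at infinity.*

### Proof of Theorem 1

Take $h_n=n$ and $\ell_n=n^{3/2}$, with $n$ large. Choose $r_0\geq1$ so that $B_{r_0/2}$ contains the obstacles and $\operatorname{supp}f$.

Let $\mathcal V_n$ be the space of symmetric solenoidal $v\in H^1(D_n)$ that vanish on the obstacles and satisfy $v\cdot\nu=0$ on $\Gamma_n$. Such a field is $\operatorname{curl}\zeta$ for some $\zeta\in H^2\cap H^1_0(D_n)$. Since $D_n$ is convex, $\|\nabla v\|_2\le\|\operatorname{rot}v\|_2$.

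**Step 1: extension of $a$.** We construct a symmetric solenoidal field $A$, independent of $n$, with $A=a$ on $\partial\Omega$, $\nabla A\in L^2(\Omega)$, and
$$
\|A^\perp\cdot v\|_{L^2(\Omega\cap D_n)}\le\tfrac12\|\nabla v\|_2\qquad(v\in\mathcal V_n). \tag{3.1}
$$
If $N=0$, take $A=0$. Otherwise, for $\varepsilon>0$ choose an even $k\in C_c^\infty(-1,1)$ with $\int k=1$ and $0\le k(\eta)\le\varepsilon/|\eta|$.

An obstacle $\mathcal O_j$ that meets the axis has an interior point $(x_j,0)$. With $\xi=x-x_j$ and $\eta=y/\sqrt\xi$, put
$$
A_j=k(\eta)\Big(\frac1{\sqrt\xi},\frac{\eta}{2\xi}\Big)\quad(\xi>0),\qquad A_j=0\quad(\xi\le0).
$$
Away from $(x_j,0)$ this field is smooth, symmetric and solenoidal. It carries unit flux out of $\mathcal O_j$. In $\Omega$ we have $|\nabla A_j|\le C_\varepsilon/\xi$ on its support, so $\nabla A_j\in L^2(\Omega)$. Moreover,
$$
|A_j^\perp\cdot v|\le\varepsilon\big(|v_2|/|y|+|v_1|/\xi\big)\mathbf 1_{\{y^2<\xi\}}.
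$$

Since $v_2$ is odd, Hardy's inequality gives $\|v_2/y\|_2\le2\|\nabla v\|_2$. For the second term, apply
$$\int_0^\ell g^2\xi^{-3/2}d\xi\le16\int_0^\ell (g')^2\xi^{1/2}d\xi$$
to $g(\xi)=v_1(x_j+\xi,\eta\sqrt\xi)$ and integrate over $|\eta|<1$. Here $g$ vanishes on a fixed neighbourhood of $\xi=0$, so $|g'|\le C|\nabla v|$. We obtain $\|A_j^\perp\cdot v\|_2\le C\varepsilon\|\nabla v\|_2$, with $C$ independent of $n$ and $\varepsilon$.

Let $\phi_j$ be the flux of $a$ out of $\mathcal O_j$, and fix $\varepsilon$ with $C\varepsilon\sum|\phi_j|\le\frac14$. The datum $a-\sum\phi_jA_j$ has zero flux through every boundary component. Hopf's construction ([5, §IX.4] or [4, §IV.2]) extends it to a solenoidal $A_0\in H^1$, supported near $\partial\Omega$, with $\||A_0||v|\|_2\le\frac14\|\nabla v\|_2$. We symmetrize $A_0$ and set $A=A_0+\sum\phi_jA_j$. This proves (3.1).

The support of $A$ meets $\Gamma_n$ only in the flat part of its right side. Hence $\int_{\Gamma_n}|A\cdot\nu|\le\sum|\phi_j|$.

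**Step 2: the problem in $\Omega\cap D_n$.** We seek $u_n=A+v$ with $v\in\mathcal V_n$ and
$$
\int\omega_n\operatorname{rot}\varphi+\int\omega_nu_n^\perp\cdot\varphi=\int f\cdot\varphi\qquad(\varphi\in\mathcal V_n). \tag{3.2}
$$
Since $u_n^\perp\cdot v=A^\perp\cdot v$, the left side with $\varphi=v$ is at least $\frac12\|\operatorname{rot}v\|_2^2-C\|\operatorname{rot}v\|_2$. Galerkin's method therefore gives a solution, and it satisfies
$$
\|\nabla v\|_2^2\le C+C\Big|\int f\cdot v\Big|. \tag{3.3}
$$

By parity, (3.2) also holds for test fields that are not symmetric. So $u_n$ is a weak Navier–Stokes solution with a single-valued pressure.

Now take $\varphi=\operatorname{curl}\zeta$, where $\zeta$ is supported near $\Gamma_n$ and vanishes on $\Gamma_n$. This gives $\int\omega_n(\Delta\zeta+u_n\cdot\nabla\zeta)=0$, the very weak form of
$$\Delta\omega_n=\operatorname{div}(u_n\omega_n),\qquad \omega_n|_{\Gamma_n}=0.$$
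We have $u_n\omega_n\in L^q$ for $q<2$. Local stream functions solve $-\Delta\psi_n=\omega_n$ with smooth Dirichlet data on $\Gamma_n$. Bootstrapping these two Dirichlet problems shows that $u_n$ is smooth up to $\Gamma_n$, with $\omega_n=0$ there.

**Step 3: uniform bounds.** We claim that
$$
\|v\|_{L^4(B_{r_0})}\le C(1+\|\nabla v\|_2), \tag{3.4}
$$
with $C$ depending only on $\Omega$ and $r_0$. If $N\ge1$, this holds because $v$ vanishes on the obstacles.

If $N=0$, then $v=u_n$ has mean zero on $(-n,n)^2$, because $v_2$ is odd and there is no flux through vertical sections. The Poincaré and trace inequalities give $|\bar v(n/2)|\le C\|\nabla v\|_2$. By (B), either $|\bar v(r_0)|\le1$ or $|\bar v(r_0)|\le C\|\nabla v\|_2$. This proves (3.4).

By (3.3) and (3.4), the Dirichlet integrals and the local norms of $u_n$ are bounded. A subsequence converges weakly in $H^1_{\rm loc}(\overline\Omega)$ to a symmetric D-solution $u$ with $u=a$ on $\partial\Omega$. After normalizing the pressures, interior regularity gives smooth convergence on compact subsets of $\{r\ge r_0\}$. Theorem 3 now gives $u\to0$. ∎

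### Proof of Theorem 2

Let $\zeta$ be a radial cutoff, supported in $B_1$ and equal to $1$ near $0$. For $\varepsilon<\frac18$, define the truncated Stokeslet
$$
A=\frac F{4\pi}\operatorname{curl}\big(\zeta(z/\varepsilon)\,y\log(\varepsilon/r)\big).
$$
Then $\|A\|_4=CF\varepsilon^{1/2}$, and $-\Delta A+\nabla q=F\delta_0e_1-g$ for a compactly supported $q$ and some $g\in C_c^\infty(B_{1/4})$.

Let $\eta_n$ be radially decreasing mollifiers with shrinking supports. Let $u_n\in\mathcal V_n$ solve (3.2) with $N=0$ and $f=F\eta_ne_1$. Testing with $v=u_n-A*\eta_n$ gives
$$
\|\nabla v\|_2^2\le\int(g*\eta_n)\cdot v+\int(u_n\cdot\nabla v)\cdot(A*\eta_n).
$$
Since $v=u_n$ outside $B_{1/2}$, the proof of (3.4) applies with $r_0=1$ and an absolute constant. The right side is therefore at most
$$C_{\varepsilon,F}(1+\|\nabla v\|_2)+CF\varepsilon^{1/2}\|\nabla v\|_2^2 .$$
For a small fixed $\varepsilon$, this bounds $\|\nabla v\|_2$ uniformly in $n$. A subsequence of $u_n$ converges in $L^4_{\rm loc}$ to a solution $u\in A+H^1_{\rm loc}$, and Theorem 3 gives $u\to0$.

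For $y>0$ we have $-L\omega_n=-F\partial_y\eta_n\ge0$. The maximum principle gives $\omega_n\ge0$ there, and then $\psi_n\ge0$ for the stream function that vanishes on the axis. The limit $\omega$ is not zero, since $\operatorname{rot}A\notin L^2$. The strong maximum principle and Hopf's lemma give the strict inequalities. ∎

## 4. Maximum principles and the energy flux

We now work under the hypotheses of Theorem 3. Constants $C$ may depend on the sequence, but not on $n$ or on the parameters $T,S,K$ introduced below. Constants $c_0,C_0$ are absolute. The index $n$ is always taken large.

Write $G_n^+=G_n\cap\{y\ge0\}$, and $\partial^+P=\partial P\cap\{y\geq0\}$ for a set $P$. On $G_n^+$ choose the stream function $\psi_n$ that vanishes on the positive $x$-axis. It equals $\phi/2$ on the negative $x$-axis, and
$$
|\psi_n|\le C\quad\text{on }\Gamma_n\cap\{y\ge0\}. \tag{4.1}
$$

By (A) and symmetry, $u\to\mu e_1$ for some $\mu\in\mathbb R$. We subtract one constant from all the pressures so that $\Phi\to0$ at infinity.

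**Lemma 4.** *Let $P$ be an open disc or coordinate rectangle centred at $0$, with $\overline{B_{r_0}}\subset P\Subset D_n$. The maxima of $\pm\omega_n$ over $G_n^+\setminus P$ are attained on $\partial^+P$. For every $c\in\mathbb R$,*
$$
\max_{G_n^+\setminus P}|\gamma_n-c|\le\max_{\partial^+P}\big(|\gamma_n-c|+|\phi\,\omega_n|\big).
$$

*Proof.* The first claim holds because $L\omega_n=0$ and $\omega_n$ vanishes on the axis and on $\Gamma_n$.

For the second, put $\gamma^0=\gamma_n$ and $\gamma^1=\gamma_n-\frac\phi2\omega_n$. These are the functions $\gamma$ associated with $\psi_n$ and $\psi_n-\phi/2$. The first extends as a smooth even solution across the positive half-axis, and the second across the negative half-axis. They agree on the axis.

Suppose the maximum of $\max(\gamma^0,\gamma^1)$ over $G_n^+\setminus P$ is attained by $\gamma^i$ at a point $z_0\notin\partial^+P$. If $z_0$ lies on the axis, choose $i$ so that $\gamma^i$ is even near $z_0$.

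If $z_0\in\Gamma_n$, the tangential derivatives of $\gamma^i$ and $\omega_n$ vanish at $z_0$. Then (2.1) gives $\nabla\omega_n(z_0)=0$, so $\nabla\gamma^i(z_0)=0$.

In every case, the strong maximum principle or Hopf's lemma shows that $\gamma^i$ is constant. So the maximum is always attained on $\partial^+P$. The same argument applies to the minimum of $\min(\gamma^0,\gamma^1)$. ∎

By (2.1), the energy flux $E(r)=\int_{\partial B_r}J\cdot\nu$ decreases to a finite limit $E_\infty$.

**Lemma 5.** *The functions $\gamma$ and $\psi\omega$ tend to zero uniformly at infinity in $\{y\ge0\}$, and $E_\infty\ge0$.*

For $\phi=0$ the first assertion goes back to Amick [1].

*Proof.* In (2.2) take $g=\eta\min(\sqrt{1+\psi^2},k)$. Here $\eta$ is a standard cutoff that vanishes near $\partial B_{r_0}$ and outside $B_{2R}$, and equals $1$ for $2r_0\le r\le R$.

Recall that $u$ is bounded, $u\cdot\nabla\psi=0$ and $\omega\in L^2$. Letting $R\to\infty$ and then $k\to\infty$, we obtain
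$$
\int_{r>2r_0,\ y>0}|\nabla\gamma|^2=\int_{r>2r_0,\ y>0}(1+\psi^2)|\nabla\omega|^2<\infty .
$$
So the oscillation of $\gamma$ tends to zero along some sequence of half-circles going to infinity. On the axis, $\gamma=\Phi\to0$. The maximum principle between consecutive half-circles gives $\gamma\to0$. Hence $\psi\omega=\gamma-\Phi\to0$.

On the upper half of $\Gamma_n$ we have $\Phi_n=\gamma_n$. By (2.1) and Lemma 4,
$$
\int_{\partial B_r}J_n\cdot\nu=\int_{G_n\setminus B_r}\omega_n^2+\int_{\Gamma_n}\Phi_n\,u_n\cdot\nu\ \ge\ -C\max_{\partial^+B_r}(|\gamma_n|+|\omega_n|).
$$
Let $n\to\infty$ and then $r\to\infty$. ∎

## 5. Decay of vorticity where the flow is almost uniform

**In Sections 5–7 we suppose that $\mu\ne0$ and derive a contradiction.** The hypotheses of Theorem 3 are invariant under reflection in the $y$-axis and under the Navier–Stokes scaling. We may therefore assume $\mu=1$. Then $\psi\ge y/2-C$ for $y\geq 0$, so Lemma 5 gives $y\omega\to0$.

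Let $\delta\in(0,\frac1{100})$ be an absolute constant, to be fixed in Lemma 7. Choose $\rho\ge2r_0+2$ so that $|u-e_1|+|y\omega|\le\delta/2$ for $r\ge\rho$. Let $R_n$ be the largest number not exceeding $h_n/4$ such that
$$
|u_n-e_1|+|y\omega_n|\le\delta\qquad\text{for }\rho\le r\le R_n. \tag{5.1}
$$
Then $R_n\to\infty$. If $R_n<h_n/4$, equality holds in (5.1) somewhere on $\partial B_{R_n}$.

Integration along vertical lines and the interior gradient estimate for $L\omega_n=0$ give
$$
|\psi_n-y|\le\delta y+C\qquad(\rho\le r\le R_n,\ y\ge0), \tag{5.2}
$$
$$
|\nabla\omega_n(z)|\le C\max_{|z'-z|\le1}|\omega_n(z')|\qquad(\rho+1\le r\le R_n-1). \tag{5.3}
$$

**Lemma 6.** *For $\rho\le r\le R_n/2$ we have $|\omega_n|\le Cr^{-3/4}$ and $|\nabla u_n|\le Cr^{-2/3}$.*

*Proof.* For $r\le4\rho$ this follows from local convergence. Let $2\rho\le\lambda\le R_n/4$. By (2.2),
$$\int_{\lambda<r<2\lambda}|\nabla\omega_n|^2\le C/\lambda .$$
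So on some circle of radius between $\lambda$ and $2\lambda$ we have $\int\omega_n^2\le C\lambda^{-1}$ and $\int|\nabla\omega_n|^2\le C\lambda^{-2}$. Since $\omega_n$ vanishes on the axis, $\omega_n^2\le C\lambda^{-3/2}$ on that circle. Lemma 4 now gives $|\omega_n|\le Cr^{-3/4}$ for $\rho\le r\le R_n$.

Let $4\rho\le r\le R_n/2$. By (5.3), the $C^{1/12}$ seminorm of $\omega_n$ on the disc of radius $r/4$ about $z$ is at most $Cr^{-3/4}$. The scaled Schauder estimate for $-\Delta\psi_n=\omega_n$ gives
$$|\nabla u_n(z)|\le C(r^{-1}+r^{1/12}r^{-3/4})\le Cr^{-2/3}.\qquad ∎$$

Define a parabolic distance, parabolic boxes, and the maxima of vorticity outside them:
$$
d=|x|+y^2,\qquad P_T=\{|x|<T,\ |y|<\sqrt T\},\qquad M_n^\pm(T)=\max_{G_n^+\setminus P_T}(\pm\omega_n)\ge0 .
$$
Let $W$ be the dipole solution of the heat equation:
$$
W(t,s)=s\,t^{-3/2}e^{-s^2/4t}\quad(t>0),\qquad W(t,s)=0\quad(t\le0).
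$$

**Lemma 7.** *There is $T_0$ such that*
$$
S\,M_n^\pm(S)\le C\,T\,M_n^\pm(T)\qquad\text{for }T_0\le T\le S\le R_n/4. \tag{5.4}
$$
*There are also a constant $s_0$ and a function $t(x)$, with $t(x)/x\to1$ as $x\to\infty$, such that on $\{y\ge0\}\setminus P_{T_0}$ the limit solution satisfies*
$$
|\omega|\le C\big(W(t(x),\psi+s_0)+d^{-7/6}\big)\le C\beta,\qquad \beta:=x_+^{1/2}d^{-3/2}+d^{-7/6}. \tag{5.5}
$$

*Proof.* We drop the index $n$ from $u_n$, $\psi_n$ and $\omega_n$.

**Step 1: coordinates.** By (5.2), we can fix $s_0$ so that $s=\psi+s_0$ satisfies
$$(1-\delta)y+1\le s\le(1+\delta)y+C.$$
By Lemma 6, we can fix $\rho_1\ge\rho$ with $|\nabla u|\le\delta$ for $\rho_1\le r\le R_n/2$. Let $\zeta$ be smooth with $0\le\zeta'\le1$, equal to $0$ on $(-\infty,\rho_1]$ and to $1$ on $[\rho_1+2,\infty)$. Define $t=t(x)$ by
$$
t(0)=0,\qquad t'(x)=1+\zeta(x)\big(u_1(x,0)-1\big).
$$
Then $|t'-1|\le\delta$ and $|t''|\le2\delta$. Put
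$$\sigma=|t|+s^2,\qquad \kappa=u\cdot(u-t'e_1)+t''.$$

We work in $\{y\ge0,\ r\le R_n/2\}\setminus P_{T_0}$. If $T_0$ is large, (5.1) and Lemma 6 give
$$
d/2\le\sigma\le2d,\qquad |\kappa|\le5\delta,\qquad|\omega|\le3\delta\sigma^{-1/2}. \tag{5.6}
$$
For $x\ge\rho_1+2$ we have $|u-t'e_1|=|u(x,y)-u(x,0)|\le Cyx^{-2/3}$. Since $\kappa$ is bounded for smaller $x$, it follows that
$$
|\kappa|\le C\sigma^{1/2}t^{-2/3},\qquad|\omega|\le Ct^{-2/3}\qquad\text{when }t>0. \tag{5.7}
$$
Let $\mathcal H=\partial_t-\partial_s^2$. For a function $b(t,s)$, the chain rule gives
$$
Lb=-|u|^2\,\mathcal Hb+\kappa b_t-\omega b_s+(t')^2b_{tt}-2t'u_2b_{ts}. \tag{5.8}
$$

**Step 2: a barrier with the sharp decay.** Say that $b$ has degree $-k$ if $b(\lambda t,\sqrt\lambda s)=\lambda^{-k}b(t,s)$ for all $\lambda>0$. The function $W$ has degree $-1$, is smooth away from the origin, and satisfies $\mathcal HW=0$.

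Let $\alpha=7/6$. On $\{s\ge0\}\setminus\{0\}$ choose a smooth positive $Q_0$ of degree $-\alpha$ that equals $(s^2-9t)^{-\alpha}$ near $\{t\le0\}$ and $(t+s^2)^{-\alpha}$ near $\{s=0,\ t>0\}$. On these two sets, respectively,
$$
\mathcal HQ_0\ge\alpha\big(11-4(\alpha+1)\big)(s^2-9t)^{-\alpha-1}>0,\qquad \mathcal HQ_0=\alpha t^{-\alpha-1}>0 .
$$
Everywhere else $W>0$, and $\mathcal H(-t^{-1/6}W)=\frac16t^{-7/6}W>0$.

By homogeneity and compactness of $\{\sigma=1,\ s\ge0\}$, there are absolute constants $k_1,k_2>0$ such that $Q=Q_0-k_1t^{-1/6}W$ satisfies
$$
\mathcal HQ\ge c_0\sigma^{-13/6},\qquad Q+k_2\sigma^{-1/6}W\ge c_0\sigma^{-7/6}.
$$

For $b=Q$, the last four terms of (5.8) are bounded by $C_0(\delta+\sigma^{-1/2})\sigma^{-13/6}$, by (5.6). We now fix $\delta$ small, and then take $T_0$ large, so that
$$LQ\le-\tfrac12c_0\sigma^{-13/6}.$$

For $t>0$ we have $|W_t|\le C_0t^{2/3}\sigma^{-8/3}$ and $|W_s|\le C_0t^{2/3}\sigma^{-13/6}$. Also $|W_{tt}|+|W_{ts}|\le C_0\sigma^{-5/2}$ for $\sigma\geq1$. Hence (5.7) and (5.8) give $|LW|\le C\sigma^{-13/6}$.

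Set $b_T=2k_2W+T^{1/6}Q$. After enlarging $T_0$, for $T\ge T_0$ we have, outside $P_T$,
$$
Lb_T\le0,\qquad c_0T^{1/6}\sigma^{-7/6}\le b_T\le C_0\big(W+T^{1/6}\sigma^{-7/6}\big)\le C/\sigma. \tag{5.9}
$$

**Step 3: a barrier for the outer boundary.** Put
$$g_S=100\,S^{-1/4}s^{1/2}+(x/S)^2.$$
On the upper half of $\overline{P_S}\setminus P_T$ we have $s\le2\sqrt S$, and
$$
Ls^{1/2}=-\tfrac14s^{-3/2}(|u|^2+2s\omega)\le-\tfrac18s^{-3/2},\qquad L(x/S)^2\le3/S .
$$
So $Lg_S\le0$ there. Also $g_S\ge1$ on $\partial^+P_S$. Finally, there is an absolute $\theta\in(0,1)$ such that $g_S\le\frac12$ on $\partial^+P_{\theta S}$ whenever $\theta S\ge T_0$.

**Step 4: comparison.** By (5.9), $Tb_T$ is bounded below on $\partial^+P_T$ by a positive constant. Since $\omega=0$ on the axis, the maximum principle gives
$$
\pm\omega\le C\,TM_n^\pm(T)\,b_T+M_n^\pm(S)\,g_S\qquad\text{on the upper half of }P_S\setminus P_T. \tag{5.10}
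$$
If $\theta S\ge T$, evaluate this on $\partial^+P_{\theta S}$ and use Lemma 4:
$$
M_n^\pm(S)\le M_n^\pm(\theta S)\le C\,TM_n^\pm(T)/S+\tfrac12M_n^\pm(S).
$$
This gives (5.4). If $\theta S<T$, then (5.4) follows from $M_n^\pm(S)\le M_n^\pm(T)$.

To obtain (5.5), take $T=T_0$ in (5.10), let $n\to\infty$, and then let $S\to\infty$. The second inequality in (5.5) follows from $W\le C_0t_+^{1/2}\sigma^{-3/2}$. ∎

Taking $T=T_0$ in (5.4), and using local convergence on bounded sets, we get
$$
|\omega_n|\le C/\min(d,R_n)\qquad\text{on all of }G_n. \tag{5.11}
$$

## 6. The vorticity has one sign to leading order

**Lemma 8.** *For each $\varepsilon\in(0,\frac14]$, we have $R_nM_n^-(\varepsilon R_n)\to0$.*

*Proof.* By Lemma 4, $M_n^-(T)\to m(T):=\max_{\partial^+P_T}(-\omega)$. By (5.4), it is enough to prove
$$
\liminf_{T\to\infty}T\,m(T)=0. \tag{6.1}
$$
This statement concerns only the limit solution.

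**Step 1: the energy flux as a moment of $\omega$.** By (5.5), (5.3) and (2.1), for large $d$,
$$
|\omega|+|\nabla\omega|+|\nabla\Phi|\le C\beta,\qquad|\Phi|\le Cd^{1/2}\beta .
$$
The second bound follows by integrating $\Phi_y$ from infinity.

Let $I(\xi)=\int_{\mathbb R}J_1(\xi,y)\,dy$. As $\xi\to+\infty$, these bounds give $I(-\xi)\to0$, and the divergence theorem gives $I(\xi)-I(-\xi)\to E_\infty$.

On the line $x=\xi$, the integral $\int(|\Phi|+|y|\beta)\,dy$ is bounded and $u\to e_1$ uniformly. Since $\Phi_y=\omega_x-\omega u_1$, integration by parts gives
$$
E_\infty=\lim_{\xi\to\infty}\int_{\mathbb R}\Phi(\xi,y)\,dy=\lim_{\xi\to\infty}\int_{\mathbb R}y\,(\omega-\omega_x)(\xi,y)\,dy. \tag{6.2}
$$
The region $|y|>K\sqrt\xi$ contributes at most $C/K+C\xi^{-1/6}$ to the last integral.

**Step 2: a parabolic limit.** For $x>\rho$, extend $\psi$ as an odd function of $y$. The map $y\mapsto\psi(x,y)$ is a diffeomorphism of $\mathbb R$, and $\psi_y\to1$ uniformly as $x\to\infty$. Define
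$$
w_T(X,Y)=T\omega(x,y),\qquad\text{where }x=TX,\quad\psi(x,y)=\sqrt T\,Y .
$$
By (5.5), $|w_T|\le C|W|+o(1)$ locally uniformly in $\{X>0\}$ as $T\to\infty$.

From (2.2) and $|\omega|\le C/d$ we get $\int_{T<x<2T}|\nabla\omega|^2\le CT^{-3/2}$. So there is $X_T\in(1,2)$ with
$$
\int_{\mathbb R}|\nabla\omega(TX_T,y)|^2dy\le CT^{-5/2}. \tag{6.3}
$$
In particular, $\partial_Yw_T(X_T,\cdot)$ is bounded in $L^2(\mathbb R)$. Along a sequence $T\to\infty$ we may assume that $X_T\to X_*$, that $w_T\to w$ weakly-$*$ in $L^\infty_{\rm loc}$, and that $w_T(X_T,\cdot)\to w_*$ locally uniformly.

Let $\varphi\in C_c^\infty(\{X>0\})$ and $\tilde\varphi=\varphi(x/T,\psi/\sqrt T)$. Since $u\cdot\nabla\psi=0$, and $\omega=O(1/T)$ on the support of $\tilde\varphi$,
$$(\Delta+u\cdot\nabla)\tilde\varphi=T^{-1}\big(\varphi_X+\varphi_{YY}+o(1)\big).$$
Green's identity for $L\omega=0$ reads
$$
\int_{x>\xi}\omega\,(\Delta+u\cdot\nabla)\tilde\varphi=-\int_{x=\xi}\big(\omega\tilde\varphi u_1+\omega\tilde\varphi_x-\omega_x\tilde\varphi\big)\,dy .
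$$
Multiply by $\sqrt T$ and pass to the limit. Taking $\xi$ to the left of the support gives $w_X=w_{YY}$. Taking $\xi=TX_T$, the last two boundary terms are $O(T^{-1/2})$ by (5.5) and (6.3), and we get $w_*=w(X_*,\cdot)$.

**Step 3: identification of $w$.** The function $w$ solves the heat equation, is odd in $Y$, and satisfies $|w|\le C|W|$. Hence both
$$m_1=\int Yw\,dY\qquad\text{and}\qquad e^{k^2X}\int w\sin(kY)\,dY$$
are independent of $X$. Since $\int|Y|^3|W|\,dY=O(X)$, letting $X\to0$ shows that the second quantity equals $km_1$. Therefore $w=cW$ for a constant $c$.

Now use (6.2) with $\xi=TX_T$. By (6.3), $\int_{|y|\le K\sqrt\xi}|y\omega_x|\,dy\to0$ for each $K$. Thus
$$
E_\infty=c\int_{\mathbb R}YW(X_*,Y)\,dY=4\sqrt\pi\,c .
$$
Lemma 5 gives $c\ge0$.

**Step 4: proof of (6.1).** Fix $K\ge2$. Along our sequence, consider the upper half of the boundary of the rectangle
$$\{|x|<TX_T,\ |y|<K\sqrt T\}\subset P_{K^2T}.$$
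On its right side, $-T\omega\le o(1)$ because $c\ge0$. On its left side and its top, (5.5) gives $T|\omega|\le CK^{-3}+o(1)$. Lemma 4, in the limit $n\to\infty$, gives
$$K^2T\,m(K^2T)\le C/K+o(1).$$
Since $K$ is arbitrary, (6.1) follows. ∎

## 7. Rescaling and the end of the proof

### 7.1 The Euler limit

Write $R=R_n$ and define
$$
U_n(z)=u_n(Rz),\quad\Psi_n(z)=R^{-1}\psi_n(Rz),\quad Z_n(z)=R\,\omega_n(Rz),\quad\Pi_n(z)=\Phi_n(Rz).
$$
Passing to a subsequence, let $h_n/R\to h\in[4,\infty]$. Note that $\ell_n/R\to\infty$. Put $\Sigma=\mathbb R\times(0,h)$.

The Dirichlet integrals of $U_n$ are bounded, and $|U_n-e_1|\le\delta$ for $\rho/R\le r\le1$. By (5.11), $Z_n$ is bounded outside each neighbourhood of $0$. So, along a subsequence, on compact subsets of $\{|y|<h\}\setminus\{0\}$ we have $U_n\to U$ uniformly and $Z_n\to Z$ weakly-$*$.

The limit satisfies $\nabla U\in L^2$. Also $Z\in L^\infty$, because (5.11) gives $\limsup|Z_n|\le C$ off the axis. Since $U$ is bounded near $0$, it belongs to $H^1$ across $0$. Its divergence is zero and its vorticity is bounded, so it is continuous there too.

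Write $U=\operatorname{curl}\Psi$ with $\Psi$ odd in $y$. Then $\Psi_n\to\Psi$ in the upper half, and $-\Delta\Psi=Z$. If $h<\infty$, then (4.1) and the local $H^2$ bounds up to the upper boundary give $\Psi=0$ on $\{y=h\}$.

The limit has three further properties.

**(a) $Z\ge0$ in $\Sigma$.** This follows from Lemma 8.

**(b) $U(0)=e_1$.** The mean of a solenoidal field satisfies
$$\frac{d}{dr}\bar u_{n,1}=-\frac1{2\pi}\int_0^{2\pi}\omega_n\sin\vartheta\,d\vartheta .$$
Since $|y|/d\le d^{-1/2}\le Cr^{-1/2}$, estimate (5.11) bounds the right side by $Cr^{-3/2}+C/R$. Integrating from $r_1$ to $\varepsilon R$ and letting $n\to\infty$ gives
$$|\bar U_1(\varepsilon)-\bar u_1(r_1)|\le Cr_1^{-1/2}+C\varepsilon .$$
Now let $r_1\to\infty$ and $\varepsilon\to0$. The second component of $U(0)$ vanishes by symmetry.

**(c) $Z$ is constant on each component of $\Sigma\cap\{\Psi\ne0\}$.** By Lemmas 4 and 5, $\gamma_n(Rz)\to0$ uniformly outside each neighbourhood of $0$. So $\Pi_n=\gamma_n(R\,\cdot)-\Psi_nZ_n$ is locally bounded. By (2.1),
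$$
\nabla\Pi_n=R^{-1}\nabla^\perp Z_n-Z_nU_n^\perp,\qquad\Delta\Pi_n=-\operatorname{div}(Z_nU_n^\perp).
$$
The second equation gives local Hölder bounds. So a subsequence of $\Pi_n$ converges locally uniformly in $\{|y|<h\}\setminus\{0\}$ to a function $\Pi$, with
$$\Pi=-\Psi Z,\qquad \nabla\Pi=-Z\nabla\Psi .$$
Where $\Psi\ne0$, the function $Z=-\Pi/\Psi$ is locally Lipschitz, and these identities give $\nabla Z=0$. This proves (c). We have also shown that
$$
\Psi_nZ_n\to\Psi Z\quad\text{locally uniformly in }\{0\le y<h\}\setminus\{0\}. \tag{7.1}
$$

### 7.2 The limit domain is a half-plane

Suppose $h<\infty$. Since $\Psi=0$ on $\partial\Sigma$ and $\nabla^2\Psi\in L^2$, we have $\Psi\in H^2(\Sigma)$. So $\Psi\to0$ at infinity.

By (a) and (b), $\Psi$ is superharmonic and not identically zero. Hence $\Psi>0$ in $\Sigma$. By (c), $Z$ is constant in $\Sigma$. Since $Z\in L^2$ and $\Sigma$ has infinite area, $Z=0$. Then $\Psi=0$, contradicting (b).

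Thus $h=\infty$. In particular, $R_n<h_n/4$ for large $n$.

### 7.3 The limit stream function is nonnegative

Since $\Psi_y\ge1-\delta$ in $B_1$, the upper half of $B_1$ lies in one component $\mathcal C$ of $\Sigma\cap\{\Psi>0\}$. Let $Z_0\ge0$ be the value of $Z$ on $\mathcal C$.

**Lemma 9.** *$\Psi\ge0$ in $\Sigma$.*

*Proof when $Z_0=0$.* Since $\nabla U\in L^2$, there are radii $r_k\to\infty$ such that the oscillation of $U$ on $\partial B_{r_k}$ tends to zero. Put $\lambda_k=\bar U_1(r_k)$. Integrating along the circle from the nearest point of the axis gives
$$|\Psi-\lambda_ky|\le\varepsilon_ky\quad\text{on }\partial^+B_{r_k},\qquad \varepsilon_k\to0 .$$
The function $\Psi$ is harmonic in $\mathcal C$ and vanishes on $\partial\mathcal C$. So $\Psi\le(\lambda_k+\varepsilon_k)_+\,y$ in $\mathcal C\cap B_{r_k}$, and (b) forces $\lambda_k+\varepsilon_k\ge1$. Hence $\Psi\ge0$ on $\partial^+B_{r_k}$ for large $k$. Since $\Psi$ is superharmonic, $\Psi\geq 0$ in $\Sigma$.

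*Proof when $Z_0>0$.* We show that $\omega_n$ itself is nonnegative in the upper half-plane outside a thin box. We return to the original variables and drop the index $n$ from $u_n,\psi_n,\omega_n,\Phi_n,\gamma_n,J_n$. Put $P=P_{R/16}$. By (5.11), (5.3) and (2.1),
$$
|\omega|+|\nabla\omega|+|\nabla\Phi|\le C/R\qquad\text{in }B_{R/2}\setminus P. \tag{7.2}
$$

**Step 1: the oscillation of $\gamma$.** Choose a smooth $\chi\ge0$ supported in $(\sqrt R,2\sqrt R)$, with $\int\chi=1$, $\chi\le CR^{-1/2}$ and $|\chi'|\le C/R$. For $|x|\le R/4$ put
$$
j(x)=\int_{\sqrt R/2}^{3\sqrt R}\chi(\psi)J_1\,dy .
$$
By (5.2), the integrand vanishes near both endpoints. By (2.1) and (7.2),
$$\operatorname{div}(\chi(\psi)J)=-\chi\omega^2+\chi'\omega|u|^2=O(R^{-2}).$$
So $j'=O(R^{-3/2})$, and $j(x)=c_n+O(R^{-1/2})$ with $c_n=j(0)$.

Since $J_1=\Phi\psi_y-\omega u_2$, the number $j(x)$ is a weighted average of $\Phi(x,\cdot)$, up to an error $O(1/R)$. Using (7.2) on vertical segments of length at most $3\sqrt R$, we find $|\Phi-c_n|\le CR^{-1/2}$ on $\partial^+P$. Also $|\psi\omega|\le CR^{-1/2}$ there. Lemma 4 gives
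$$
|\gamma-c_n|\le CR^{-1/2}\qquad\text{on }G_n^+\setminus P. \tag{7.3}
$$

**Step 2: positivity at height $K\sqrt R$.** In the region $\{|x|\le R/3,\ \sqrt R\le y\le R/8\}$, where $\psi$ is comparable to $y$, put
$$q=\omega-\frac{\gamma-c_n}{\psi}=-\frac{\Phi-c_n}{\psi}.$$
By (2.1),
$$
\nabla q=-\frac{\nabla^\perp\omega}{\psi}+(\gamma-c_n)\frac{\nabla\psi}{\psi^2}.
$$
With (7.2) and (7.3), this gives
$$|\nabla q|\le CR^{-3/2},\qquad q_y=-(\omega/\psi)_x+O(R^{-1/2}y^{-2}).$$

Let $K\ge1$ and $|x|\le R/4$. Integrate the last identity over $[x,x+R^{1/4}]\times[K\sqrt R,R/8]$ and divide by $R^{1/4}$. Using the gradient bound to replace horizontal averages by point values, we get
$$
|q(x,K\sqrt R)-q(x,R/8)|\le CR^{-5/4}\log R+\frac C{KR}.
$$
At both points $|q-\omega|\le C/(KR)$. By (7.1), $R\,\omega(x,R/8)\to Z_0$ uniformly for $|x|\le R/4$. So we can fix $K$ such that, for large $n$,
$$
\omega(x,K\sqrt R)\ge\frac{Z_0}{2R}\qquad(|x|\le R/4). \tag{7.4}
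$$

**Step 3: nonnegativity down to the axis.** Let $x_*=\pm R/8$. On the rectangle $\{|x-x_*|\le R/16,\ 0\le y\le K\sqrt R\}$ put
$$
\tau=\frac{\psi-\psi(x_*,0)}{\sqrt R}-3K\Big(\frac{16(x-x_*)}R\Big)^2 .
$$
Then $\tau\le2K$ throughout, $\tau\le0$ on the bottom, and $\tau\le-1$ on the vertical sides. Also $|\nabla\tau|^2\ge1/(2R)$ and $|L\tau|\le CK/R$. So for a large $\Lambda\ge1$, independent of $n$, the function
$$
\underline\omega=\frac{Z_0}{2R}\,e^{-2K\Lambda}\big(e^{\Lambda\tau}-1\big)
$$
satisfies $L\underline\omega\ge0$.

We have $\underline\omega\le\omega$ on the bottom, and on the top by (7.4). On the vertical sides, Lemma 8 gives, for large $n$,
$$\underline\omega\le-\frac{Z_0e^{-2K\Lambda}}{4R}\le-M_n^-(R/16)\le\omega .$$
Hence $\omega\ge\underline\omega$ in the rectangle. On $\{x=x_*\}$ we have $\tau\geq0$, so $\omega\ge0$ there.

**Step 4: conclusion.** Let $P'=\{|x|<R/8,\ |y|<K\sqrt R\}$. We have shown that $\omega\ge0$ on $\partial^+P'$. By Lemma 4, $\omega\ge0$ on all of $G_n^+\setminus P'$, so $\psi$ is superharmonic there. On the boundary of this set $\psi\ge-C$, by (4.1) and (5.2). Therefore $\psi\ge-C$ on $G_n^+\setminus P'$. Dividing by $R$ and passing to the limit gives $\Psi\ge0$. ∎

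### 7.4 Proof of Theorem 3

By Lemma 9, (a), (b) and the strong maximum principle, $\Psi>0$ in the upper half-plane. By (c), $Z$ is constant there. Since $Z\in L^2$, we get $Z=0$.

So $U$ is harmonic in $\mathbb R^2$ with $\nabla U\in L^2$, and is therefore constant. By (b), $U=e_1$. Hence $U_n\to e_1$ uniformly on $\partial B_1$.

On $\partial^+B_1$, estimates (5.2), (5.11) and (7.1) give
$$|yZ_n|\le2|\Psi_nZ_n|+C/R\to0 .$$
By symmetry,
$$
\max_{\partial B_{R_n}}\big(|u_n-e_1|+|y\omega_n|\big)\to0 .
$$
But $R_n<h_n/4$, so this maximum equals $\delta$. This contradiction shows that $\mu=0$. Theorem 3 is proved, and with it Theorems 1 and 2. ∎

## 8. The net force and slow decay

The net force on the fluid is the momentum flux
$$
\mathbf F=\int_{\partial B_r}\big(u\otimes u+pI-\nabla u-\nabla u^{T}\big)\nu ,
$$
which does not depend on $r$ for large $r$. By symmetry it is parallel to $e_1$. In the whole plane $\mathbf F=\int f$, and in Theorem 2 it is $Fe_1$.

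It is also nonzero for our solutions with $N\geq1$, $f=0$ and constant $a=\lambda e_1\ne0$. Indeed, with $\nu$ pointing into the fluid, $\mathbf F=\int_{\partial\Omega}(p\nu-\omega\nu^\perp)$. Hence
$$
a\cdot\mathbf F=\int_{\partial\Omega}J\cdot\nu=\int_\Omega\omega^2+E_\infty>0 .
$$
Here $E_\infty\ge0$ by Lemma 5, which did not assume $\mu\neq0$. Also $\omega\not\equiv0$, since an irrotational solenoidal field that is constant on $\partial\Omega$ is constant everywhere.

Finally, let $\zeta$ be a cutoff equal to $1$ on $B_1$ and supported in $B_2$. Testing the equations with $\operatorname{curl}(y\,\zeta(z/R))$ gives
$$
|\mathbf F|\le\frac CR\int_{R<r<2R}|u|^2+\frac C{R^2}\int_{R<r<2R}|u| .
$$
So $u$ is not $o(r^{-1/2})$ when $\mathbf F\ne0$. These solutions lie outside the $O(1/r)$ classes of [11, 12]. The precise rate $r^{-1/3}$ predicted in [9] remains to be proved.
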